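# Kähler–Einstein metrics are Hölder continuous on the K-moduli space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Gromov–Hausdorff distance between two Kähler–Einstein $\mathbb Q$-Fano varieties is bounded by a power of their distance in the K-moduli space. The result holds in every dimension and for all klt singularities, with no assumption on smoothability, automorphisms, or the direction of deformation. The main new tool is a quantitative Bando–Mabuchi theorem whose constants do not depend on the automorphism group or on any spectral gap.

## 1. Introduction

Spotti [Sp] considered a Kähler–Einstein (KE) del Pezzo surface $X_0$ with only nodes and with finite automorphism group. He proved that its generic partial smoothings $X_t$ carry KE metrics, which converge to that of $X_0$ in the Gromov–Hausdorff (GH) sense. The best later results are as follows.

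* Biquard–Rollin [BR] extended the gluing to non-degenerate $\mathbb Q$-Gorenstein smoothings of orbifold surfaces without holomorphic vector fields.
* Existence on nearby fibres is understood in general, through openness of K-(semi)stability and the singular Yau–Tian–Donaldson theorem [BLX, Li3, LXZ].
* KE metrics are GH continuous on the smoothable part of the K-moduli space [DS, OSS, SSY, LWX1]. There the CM line bundle has a continuous canonical metric [LWX2].
* Without smoothability, Pan–Trusiani [PT] proved uniform bounds and continuous variation of the KE currents in one-parameter families with finite automorphism groups. Guo–Song–Sturm [GSS1] proved the RCD property and a uniform partial $C^0$ estimate for singular KE metrics, and pointed out that these give a route to comparing the metric and algebraic moduli spaces.
* Hölder estimates in the *space* variable, for potentials and distances, are proved in [GKSS, GSS2].

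The general continuity results give no modulus of continuity in the *deformation* parameter. To my knowledge, rates at a singular fibre were available only in the special cases reached by gluing. We prove a polynomial rate in general.

Fix $n\ge2$ and $V>0$. Let $M$ be the projective moduli space of K-polystable $\mathbb Q$-Fano varieties of dimension $n$ and volume $V$. Let $\rho$ be the distance on $M$ induced by a projective embedding. For $P\in M$, let $X_P$ be the corresponding variety, with the distance obtained by completing its KE metric on $X_P^{\rm reg}$.

Fix a sufficiently divisible $m$. A *Tian embedding* of $X_P$ is an embedding in $\mathbb P^N$ by a basis of $H^0(-mK)$ that is $L^2$-orthonormal for a KE metric. For $P,Q$ in one connected component of $M$, let $d_T(P,Q)$ be the least Hausdorff distance between images of Tian embeddings of $X_P$ and $X_Q$.

**Theorem A.** *There are $C,\alpha>0$ with the following properties.*

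1. *$d_{GH}(X_P,X_Q)\le C\rho(P,Q)^\alpha$ for all $P,Q\in M$.*
2. *$C^{-1}\rho^{1/\alpha}\le d_T\le C\rho^\alpha$ on each connected component of $M$.*
3. *The canonical metric on the CM line bundle of $M$ (see §4) has $C^\alpha$ local weights.*

**Corollary.** *Let $(X_t)$ be a $\mathbb Q$-Gorenstein family of $\mathbb Q$-Fano varieties over a disc, with $X_0$ Kähler–Einstein. For small $t$, let $X_t'$ be the K-polystable degeneration of $X_t$. It equals $X_t$ if $\operatorname{Aut}(X_0)$ is finite. Then, for small $s,t$,*
$$d_{GH}(X'_s,X'_t)\le C|s-t|^{\alpha},\qquad \alpha=\alpha(n,V)>0 .$$

Hölder cannot be improved to Lipschitz: for cubic surfaces one must have $\alpha\le1/4$ (§8). Our exponent is not explicit. The proof of Theorem A uses two results of the preprint [GSS1], stated in (F4) below. Theorem B in §3 does not use them.

## 2. Conventions and quoted results

The letters $C,A$ denote large positive constants and $c$ a small one. They may change from line to line. Put $dd^c=\frac{i}{2\pi}\partial\bar\partial$.

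A *weight* on a $\mathbb Q$-Fano variety $X$ is a bounded plurisubharmonic (psh) weight $\varphi$ on $-K_X$. It defines a finite measure $e^{-\varphi}$ and a probability measure $\mu_\varphi=e^{-\varphi}/\int e^{-\varphi}$. The energy $E$ is determined up to a constant by
$$E(\varphi)-E(\psi)=\frac1{(n+1)V}\sum_{j=0}^n\int(\varphi-\psi)(dd^c\varphi)^j\wedge(dd^c\psi)^{n-j}.$$
It is monotone, and $E(\varphi+a)=E(\varphi)+a$ for constants $a$. The Ding functional is $D(\varphi)=-E(\varphi)-\log\int e^{-\varphi}$. A weight is KE if $(dd^c\varphi)^n=V\mu_\varphi$, and the KE metric is then $i\partial\bar\partial\varphi$.

**(F1) KE weights** [BBEGZ, Be, Li3, LXZ]. A KE weight exists if and only if $X$ is K-polystable. It is continuous, smooth on $X^{\rm reg}$, unique up to automorphisms and constants, and it minimizes $D$.

**(F2) Geodesics and positivity** [Bn, BBEGZ, HPS]. Let $S=\{0<\operatorname{Re}\tau<1\}$ and $t=\operatorname{Re}\tau$. Two weights are joined by a geodesic $\varphi_t$. This is the largest psh weight on $X\times S$ that is independent of $\operatorname{Im}\tau$ and has boundary values at most $\varphi_0,\varphi_1$. It is uniformly Lipschitz in $t\in[0,1]$, attains these boundary values, and $E(\varphi_t)$ is affine.

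Let $\Phi$ be any bounded psh weight on $X\times S$ that is continuous in $\tau$. Let $k\ge0$ with $kK_X$ Cartier, and give $H^0(-kK_X)$ the norms $\|s\|_\tau^2=\int|s|^2e^{-(k+1)\Phi_\tau}$. Then the logarithm of the dual norm of any holomorphic family of linear functionals is subharmonic. For $k=0$, this says that $-\log\int e^{-\Phi_\tau}$ is subharmonic.

This is [HPS, Theorem 21.1] on a log resolution $f:Y\to X$. Write $K_Y=f^*K_X+F-\Delta$, with $F$ effective, integral and exceptional and with the coefficients of $\Delta$ in $[0,1)$. Apply that theorem to $F-K_Y-kf^*K_X$.

**(F3) Moduli** [Xu, Ko, BLX, LXZ]. K-semistable $\mathbb Q$-Fano varieties of dimension $n$ and volume $V$ form a bounded family. K-semistability and K-stability are Zariski open in families. We work on one connected component of $M$, still written $M$, and use reduced structures.

For $m$ sufficiently divisible, the corresponding K-semistable varieties $X_z\subset\mathbb P^N$, embedded by $|-mK|$, form a locally closed subset $Z$ of a Hilbert scheme. On the universal family $\mathcal X$ we have $-mK_{\mathcal X/Z}\cong\mathcal O(1)$ locally over $Z$. There is a good quotient $\pi:Z\to M$ by $PGL(N+1)$. Each fibre contains exactly one closed orbit, the K-polystable one, and this orbit lies in the closure of every orbit of the fibre. The Deligne pairing $\langle -K_{\mathcal X/Z}\rangle^{n+1}$ descends to a $\mathbb Q$-line bundle on $M$, the dual of the CM bundle.

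**(F4) Metric input** [GSS1, Corollary 1.2 and Theorem 1.4]. The metric completion of each $X_P^{\rm reg}$ is a noncollapsed $RCD(1,2n)$ space homeomorphic to $X_P$. In particular the diameters are uniformly bounded. There are $m_0$ and $C$, depending only on $n,V$, with the following property. For every $k\ge1$, KE weight $\varphi$, and $L^2(\mu_\varphi)$-orthonormal basis $(s_i)$ of $H^0(-km_0K)$,
$$C^{-1}k^n\le\sum|s_i|^2e^{-km_0\varphi}\le Ck^n. \tag{2.1}$$
We take $m$ to be a multiple of $m_0$ with $m\ge(n+1)m_0$.

The RCD condition gives $\mu_\varphi(B(p,r))\ge cr^{2n}$ for $r\le1$. It also gives the segment inequality [CC, vR]. For Borel $g\ge0$, and the almost everywhere unique minimal geodesics $\gamma_{pq}$,
$$\iint\Big(\int_{\gamma_{pq}}g\Big)d\mu_\varphi(p)\,d\mu_\varphi(q)\le C\int g\,d\mu_\varphi. \tag{2.2}$$

**(F5) Łojasiewicz inequalities** [BCR, §2.6]. Let $f$ be continuous and semialgebraic on a compact semialgebraic set. If $g$ is continuous and semialgebraic and vanishes on $\{f=0\}$, then $|g|\le C|f|^c$. If $g$ is continuous and semialgebraic on $\{f\ne0\}$, then $|g|\le C|f|^{-A}$ there.

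## 3. A quantitative Bando–Mabuchi theorem

In this section $X$ is any $\mathbb Q$-Fano variety with $L=-mK_X$ Cartier and $h^0(L)=N+1$.

Given a weight $\varphi$, choose a basis $(s_i)$ of $H^0(L)$ that is orthonormal for $\int|s|^2e^{-m\varphi}d\mu_\varphi$. The *Bergman function* of $\varphi$ is $\sum|s_i|^2e^{-m\varphi}$. Let $\nu_\varphi$ be the law of
$$(s_0(v),\dots,s_N(v))\in\mathbb C^{N+1},$$
where $p\in X$ has law $\mu_\varphi$ and $v$ is uniform on the unit circle of $L_p^{-1}$. This measure is defined up to $U(N+1)$.

With $W_1$ the Wasserstein distance, put
$$W(\varphi,\psi)=\min_{g\in U(N+1)}W_1(\nu_\varphi,g_*\nu_\psi).$$
This is a pseudodistance. It also makes sense for weights on different varieties with the same $N$.

**Theorem B.** *Suppose that $\varphi_0,\varphi_1$ have Bergman functions at most $B$ and satisfy $D(\varphi_j)\le\inf D+\delta$. Then*
$$W(\varphi_0,\varphi_1)\le C(N,m,B)\,\delta^{1/(8N+20)}.$$

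Berndtsson's proof of uniqueness [Bn] extracts a holomorphic vector field from the equality case of (F2). We instead apply the inequality (F2) to perturbations of the geodesic.

*Proof.* The measures are supported in the ball of radius $\sqrt B$, so we may assume $0<\delta\le4^{-4}$. Normalize $\int e^{-\varphi_j}=1$ and let $\varphi_t$ be the geodesic. The function $-\log\int e^{-\varphi_t}=D(\varphi_t)+E(\varphi_t)$ is convex and vanishes at $t=0,1$. Since $E(\varphi_t)$ is affine and $D(\varphi_t)\ge\inf D$,
$$1\le\int e^{-\varphi_t}\le e^\delta. \tag{3.1}$$
Write $\langle\cdot\rangle_\tau$ for integration against $\mu_{\varphi_t}$. Let $\varpi$ be the harmonic measure on $\partial S$ seen from $\tau=1/2$.

*Step 1: a mean value inequality.* Let $g$ be a function on $X\times\bar S$, continuous in $\tau$, with $|g|\le1$ and $\varphi+g$ psh. Then $\varphi+\sqrt\delta g$ is psh. So $-\log\int e^{-\varphi_t-\sqrt\delta g}$ is bounded, continuous and subharmonic.

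On $\partial S$ this function is at most $\sqrt\delta\langle g\rangle_\tau$, by Jensen's inequality. At $1/2$ it is at least $-\delta+\sqrt\delta\langle g\rangle_{1/2}-\delta/2$, by (3.1) and Taylor's formula. Hence
$$\langle g\rangle_{1/2}\le\int\langle g\rangle_\tau\,d\varpi+\tfrac32\sqrt\delta. \tag{3.2}$$

*Step 2: a moving basis.* Choose a basis $(e_i)$ that is orthonormal for $\varphi_0$ and orthogonal for $\varphi_1$, with $\varphi_1$-norms $e^{-\lambda_i}$. The basis $s_i(\tau)=e^{\lambda_i\tau}e_i$ is orthonormal for every $\tau\in\partial S$. For such $\tau$, let $\nu_\tau$ be the measure it defines.

Fix a unit vector $\xi\in\mathbb C^{N+1}$, and put $s(\tau)=\sum\xi_is_i(\tau)$ and $R=|s(\tau)|^2e^{-m\varphi_t}$. We claim that
$$R\le B,\qquad \langle R\rangle_\tau=1\ \text{ on }\partial S,\qquad\langle R\rangle_{1/2}\ge e^{-\delta}. \tag{3.3}$$
The first bound holds because $\frac1m\log(B^{-1}\sum|s_i(\tau)|^2)$ competes in the envelope defining the geodesic. The second statement is orthonormality.

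For the third, consider the functional $e_i\mapsto\bar\xi_ie^{-\lambda_i\tau}$. It has dual norm $1$ on $\partial S$, hence dual norm at most $1$ on $S$ by (F2). It takes the value $1$ on $s(\tau)$. Thus $\int Re^{-\varphi_t}\ge1$, and (3.1) gives the claim.

*Step 3: the perturbation.* Let $b(l)$ be a smooth function with $b(-\infty)=0$ and $|b'|,|b''|\le e^l/4$. For $l\le\log B$ and $|y|\le1/4$, set
$$G(l,y)=e^l(1+y^2)+y\,b(l).$$
We have $G_{ll}\ge\frac{15}{16}e^l$, $G_{yy}=2e^l$ and $|G_{ly}|\le\frac34e^l$, so $G$ is convex. Also $0\le G\le 2B$ and $0\le G_l\le2B$. Therefore
$$(x_1,x_2,y)\longmapsto x_2+\frac{G(x_1-mx_2,y)}{2mB}$$
is convex and nondecreasing in $x_1$ and $x_2$. The supremum of its tangent planes extends it to $\mathbb R^3$ with the same properties.

Let $a$ be harmonic on $S$ and continuous on $\bar S$, with $|a|\le1$ and $a(1/2)=0$. Substitute $(\log|s(\tau)|^2,\varphi,\delta^{1/4}a)$ for $(x_1,x_2,y)$. The result is psh, so Step 1 applies to
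$$g=\frac{G(\log R,\delta^{1/4}a)}{2mB}.$$
By (3.2) and (3.3),
$$e^{-\delta}\le1+\sqrt\delta+\delta^{1/4}\int a\,\langle b(\log R)\rangle_\tau\,d\varpi+3mB\sqrt\delta.$$
The boundary value of $a$ is an arbitrary continuous function of $\varpi$-mean zero that is bounded by $1$. By duality, the function $\tau\mapsto\langle b(\log R)\rangle_\tau$ is within $C\delta^{1/4}$ of its mean in $L^1(\varpi)$.

*Step 4: Fourier transform.* For $\zeta=|\zeta|\xi\neq0$,
$$\hat\nu_\tau(\zeta):=\int e^{i\operatorname{Re}(\zeta\cdot v)}d\nu_\tau(v)=\langle J_0(|\zeta|\sqrt R)\rangle_\tau,$$
where $J_0$ is the Bessel function. Since $|J_0'(x)|\le x/2$ and $|J_0''|\le1/2$, Step 3 applies to $b(l)=|\zeta|^{-2}(1-J_0(|\zeta|e^{l/2}))$. It gives
$$\iint|\hat\nu_\tau(\zeta)-\hat\nu_{\tau'}(\zeta)|\,d\varpi(\tau)\,d\varpi(\tau')\le C\delta^{1/4}|\zeta|^2.$$
Integrate this against $(1+|\zeta|)^{-2N-5}d\zeta$. Each boundary line has harmonic measure $1/2$, so there are $\tau_0,\tau_1$ with $\operatorname{Re}\tau_j=j$ and
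$$\int|\hat\nu_{\tau_0}-\hat\nu_{\tau_1}|\,(1+|\zeta|)^{-2N-5}d\zeta\le C\delta^{1/4}.$$

Let $f$ be $1$-Lipschitz with $f(0)=0$. Cut it off outside the ball of radius $\sqrt B+1$ and mollify at scale $r\le1$. This changes $f$ by at most $r$ on the supports of the measures. The new function has Fourier transform at most $Cr^{-2N-4}(1+|\zeta|)^{-2N-5}$. Hence
$$W_1(\nu_{\tau_0},\nu_{\tau_1})\le C(r+\delta^{1/4}r^{-2N-4}).$$
Take $r=\delta^{1/(8N+20)}$. ∎

## 4. Estimates on the Hilbert scheme

Write $|z-z'|$ for the distance in a projective embedding of the Hilbert scheme. Put $d=m^nV$, and let $\theta=\frac1m dd^c\log|v|^2$ on $\mathbb P^N$, where $v\in\mathbb C^{N+1}$.

Given $z_0\in Z$, choose unitary coordinates $v=(b,w)\in\mathbb C^{n+1}\times\mathbb C^{N-n}$ such that $X_{z_0}$ misses $\{b=0\}$. For $z$ near $z_0$, the affine cone $\hat X_z$ lies in $\{|w|\le C|b|\}$ and is a branched cover of $\mathbb C^{n+1}$ of degree $d$. Denote its sheets, counted with multiplicity, by $w_1(z,b),\dots,w_d(z,b)$.

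For a linear form $l$, the product $\prod_i(T-l(w_i(z,b)))$ is a specialization of the Chow form. It is therefore polynomial in $(T,l,b)$ and regular in $z$. Fix one $l$ for which its discriminant $\Delta_{z}(b)$ is not identically zero at $z=z_0$. Put
$$\sigma_z=|\Delta_z(b)|/|b|^{d(d-1)}.$$
This is a function on $\mathbb P^n$, and the projection $X_z\to\mathbb P^n$ is étale over $\{\sigma_z>0\}$.

Fix an isomorphism $-mK_{\mathcal X/Z}\cong\mathcal O(1)$ near $z_0$. It gives Fubini–Study weights $\phi_z$ with curvature $\theta$, and measures $\beta_z=e^{-\phi_z}$. A *chart* is a sufficiently small compact semialgebraic neighbourhood of $z_0$ in $Z$, together with these choices.

**Lemma 4.1.** *Let $z,z'$ lie in a chart. Put $\eta=|z-z'|^{1/d}$, and let $0<r<1$.*

(a) *If $|b|=1$ and $(b,w)$ is within $\delta\le1$ of $\hat X_z$, then $\min_i|w-w_i(z,b)|\le C\delta^{1/d}$. Also, the Hausdorff distance satisfies $d_H(X_z,X_{z'})\le C\eta$.*

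(b) *$\theta^n\le C\beta_z$ on $X_z$. Every ambient ball of radius $r$ centred on $X_z$ has $\beta_z$-mass at least $cr^A$.*

(c) *If $\eta\le cr^A$, there is a biholomorphism $F:X_z\cap\{\sigma_z>r\}\to X_{z'}\cap\{\sigma_z>r\}$ over $\mathbb P^n$. It moves points by at most $C\eta$, and $F^*\beta_{z'}=(1+O(\eta r^{-A}))\beta_z$.*

(d) *$\beta_z(X_z)\le C$ and $\beta_z\{\sigma_z\le r\}\le Cr^c$.*

(e) *For functions $g$ and $(n,n)$-forms $\Xi$ on $\mathbb P^N$,*
$$\Big|\int g\,d\beta_z-\int g\,d\beta_{z'}\Big|\le C\|g\|_{C^{0,1}}\eta^c,\qquad\Big|\int_{X_z}\Xi-\int_{X_{z'}}\Xi\Big|\le C\|\Xi\|_{C^1}\eta^c.$$

*Proof.* (a) For unit $l$, the function $\prod_i l(w-w_i(z,b))$ is uniformly Lipschitz in $(z,b,w)$ on bounded sets, and it vanishes on $\hat X_z$. At a given point, choose $l$ with $|l(w-w_i)|\ge c|w-w_i|$ for all $i$. This proves the first assertion. It also shows that each $w_j(z',b)$ is within $C\eta$ of some $w_i(z,b)$, and conversely.

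(b) In affine coordinates $y$ on $\mathbb P^N$, each $(dy_{i_1}\wedge\dots\wedge dy_{i_n})^{\otimes m}$ is a regular section of $mK_{\mathcal X/Z}$. This gives $\theta^n\le C\beta_z$. By (a), the projection of $X_z\cap B(p,r)$ to $\mathbb P^n$ contains a ball of radius $cr^d$, which gives the mass bound.

(c) Over $\{\sigma_z>r\}$ the sheets of $X_z$ are $cr$-separated. Define $F$ by matching nearest sheets.

We have $\beta_z=|J|^{-2/m}\,\mathrm{vol}_{\mathbb P^n}$, where $J$ is the natural map from the pullback of $mK_{\mathbb P^n}$ to $mK_{\mathcal X/Z}$. The function $|J|^2$ is Lipschitz and semialgebraic on the total space, and positive where $\sigma>0$. By (F5), $|J|^2\ge c\sigma^A$. The estimate for $F^*\beta_{z'}$ follows.

(d) Compare [DGG] for one-parameter families. Choose a rational $\epsilon>0$ such that $(X_z,2\epsilon\operatorname{div}\Delta_z)$ is klt for all $z$ in a Zariski neighbourhood of $z_0$. It suffices to bound $\int\sigma_z^{-2\epsilon}d\beta_z$ locally uniformly. This integral is lower semicontinuous in $z$ by (c). So it suffices to bound it at general points of each irreducible component $T$ of the neighbourhood.

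By [AK, Theorem 2.1], there are modifications $T'\to T$ and $\mathcal Y\to\mathcal X'=\mathcal X\times_ZT'$ with the following properties. Both $T'$ and $\mathcal Y$ are smooth. The map $\mathcal Y\to T'$ is toroidal for simple normal crossing divisors $\partial\mathcal Y$ and $\partial T'$. The divisor $\partial\mathcal Y$ contains the preimage of $\{\Delta=0\}$.

Let $\Sigma$ be the pullback of $\partial T'$ to $\mathcal X'$. By inversion of adjunction, $(\mathcal X',\Sigma+2\epsilon\operatorname{div}\Delta)$ is log canonical (lc). So $(\mathcal X',\Sigma+\epsilon\operatorname{div}\Delta)$ is lc and has no lc centre inside $\{\Delta=0\}$. Outside that set, $\mathcal X'\to T'$ is smooth. Hence all lc places of the latter pair are monomial valuations along the components of $\Sigma$. Moreover, divisors of $\mathcal Y$ not contained in $\partial\mathcal Y$ have nonnegative discrepancy.

Near a point of $\mathcal Y$, take coordinates $y_i$ in which the map to $T'$ is monomial. Here $y_1,\dots,y_k$ cut out $\partial\mathcal Y$, with log discrepancies $a_i\ge0$, and the other $y_i$ are close to $1$. Put $\xi_i=-\log|y_i|$, and let $\lambda$ be the linear map that the monomial map induces on these variables.

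On a general fibre, our integrand is at most $C\exp(-2\sum_{i\le k}a_i\xi_i)$ times the Haar measure of the fibre of the monomial map. Integrating out the angles leaves an integral over part of a translate of $\ker\lambda$.

Let $V_0$ be the span of the directions $i\le k$ with $a_i=0$. Distinct positive vectors of $V_0$ define distinct lc places, and these are determined by their values on the base coordinates. Thus $V_0\cap\ker\lambda=0$. On our coordinate patch the integrand is at most $Ce^{-c\operatorname{dist}(\xi,V_0)}$, whose integrals over translates of $\ker\lambda$ are uniformly bounded. By properness, finitely many patches suffice.

(e) Take $r=\eta^a$ with $a>0$ small. Over $\{\sigma_z>r\}$, use (c) and the Cauchy estimates for the sheets on balls of radius $cr$. On the complement, use (b), (d) and $|\sigma_z-\sigma_{z'}|\le C|z-z'|$. ∎

**Normalizing the energy.** Let $M_0\subset M$ be a Zariski open set on which the descended Deligne pairing has a generator $\varsigma$, as a $\mathbb Q$-line bundle. A continuous weight $\varphi$ on $X_z$ induces a Deligne norm $|\cdot|_\varphi$ on the fibre of the pairing. By the change of metric formula, we may fix the constant in $E$ by
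$$E(\varphi)=-\frac{\log|\varsigma|^2_\varphi}{(n+1)V}\qquad(\pi(z)\in M_0).$$
From now on we use this normalization. It makes $E$ and $D$ invariant under isomorphisms between fibres.

Let $h(P)$ be the value of $D$ at a KE weight of $X_P$. The *canonical metric* on the CM bundle is dual to the Deligne metric of the KE weights normalized by $\int e^{-\varphi}=1$. Its local weight is $(n+1)Vh$.

**Lemma 4.2.** *In a chart over $M_0$, let $U\in C^\infty(\mathbb P^N)$ be $\theta$-psh on $X_z$ and on $X_{z'}$. Then*
$$|E(\phi_z+U)-E(\phi_{z'}+U)|\le C(1+\|U\|_{C^3})^{n+1}|z-z'|^c.$$

*Proof.* By Lemma 4.1(e), it suffices to treat $U=0$. The Fubini–Study Deligne metric is the Chow metric [Zh, §1]. So, up to a smooth function of $z$, $E(\phi_z)$ is a constant multiple of $\int\log|R_z|$. Here $R_z$ is a Chow form depending regularly on $z$, and the integral is over a product of unit spheres.

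For small $c$, the integrals $\int|R|^{-c}$ are bounded on compact sets of nonzero forms of fixed degree. Now integrate
$$\big|\log|R|-\log|R'|\big|\le c^{-1}|R-R'|^c(|R|^{-c}+|R'|^{-c}).\qquad∎$$

## 5. Tian embeddings

Let $\mathcal K\subset Z$ be the set of Hilbert points of Tian embeddings. A point $x\in\mathcal K$ will always come with such an embedding, and hence with a KE weight $\varphi_x$ and measures $\mu_x,\nu_x$. By (F1), any two of these data over one point of $M$ differ by a unitary transformation.

Put $u_x=-\frac1m\log\sum|s_i|^2e^{-m\varphi_x}$. Then $|u_x|\le C$ by (2.1), and $\varphi_x=\phi_x+u_x$ up to a constant. The KE norm on the cone $\hat X_x$ is $\|v\|_x^2=|v|^2e^{mu_x}$.

This section derives two consequences of (2.1) by known methods, namely effective finite generation [Li1, GKSS] and the Hörmander argument of [DS].

On $R_k=H^0(X_x,-kmK)$, use the norm $\|s\|_k^2=k^n\int|s|^2e^{-km\varphi_x}d\mu_x$. By (2.1), the Bergman functions of these norms lie between $C^{-1}$ and $C$.

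**Lemma 5.1.** (i) *Let $(g_i)$ be an orthonormal basis of $R_j$, and let $k\ge(n+1)j$. Every $s\in R_{j+k}$ can be written as $\sum g_if_i$ with $\sum\|f_i\|_k^2\le C\|s\|^2_{j+k}$.*

(ii) *Every $s\in R_k$ is the restriction of a homogeneous polynomial with coefficients at most $C_k\|s\|_k$, uniformly in $x\in\mathcal K$.*

*Proof.* Apply Skoda's division theorem [Sk], in the form used in [Li1, GKSS], on a log resolution as in (F2). It gives $s=\sum g_if_i$ with
$$\int|f|^2|g|^{-2(n+1)}d\mu_x\le(n+1)\int|s|^2|g|^{-2(n+2)}d\mu_x .$$
Here $|f|^2=\sum|f_i|^2$ and $|g|^2=\sum|g_i|^2$, in the KE pointwise norms. Since $C^{-1}\le|g|^2\le C$, this proves (i).

The same statement holds with $m_0$ in place of $m$. Apply it repeatedly with $j=1$. This writes $s\in R_k$ as a sum of products of one section of $-mK$ and $(k-1)m/m_0$ sections of $-m_0K$, all with controlled sup norms. Grouping the latter factors $m/m_0$ at a time proves (ii). ∎

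**Lemma 5.2.** *There is $\gamma>0$ such that the functions $u_x$, $x\in\mathcal K$, are uniformly $C^\gamma$ for the distance of $\mathbb P^N$.*

*Proof.* View sections as functions on the uniformly bounded set $\Omega=\{\|v\|_x\le1\}\subset\hat X_x$. Let $\Lambda_k$ be the largest Euclidean Lipschitz constant on $\Omega$ of a unit vector of $R_k$.

Lemma 5.1(ii) gives $\Lambda_k\le C_k$. Lemma 5.1(i) and Cauchy–Schwarz give $\Lambda_{j+k}\le C(\Lambda_j+\Lambda_k)$ for $k\ge(n+1)j$. Splitting $\lfloor k/(n+2)\rfloor$ off from $k$ and iterating, we obtain $\Lambda_k\le Ck^A$.

Suppose $u_x(p')\le u_x(p)$. Choose lifts $v,v'$ with $\|v\|_x=1$, $|v'|=|v|$ and $|v-v'|\le C\operatorname{dist}(p,p')$. Then $v'\in\Omega$. There is a unit vector $s\in R_k$ with $|s(v)|\ge c$, and it satisfies $|s(v')|\le C\|v'\|_x^k$.

If $\operatorname{dist}(p,p')\le c'k^{-A}$ with $c'$ small, it follows that $\|v'\|_x^k\ge c$. This means $u_x(p)-u_x(p')\le C/k$. Taking $k$ as large as allowed proves the lemma. ∎

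We extend each $u_x$ to $\mathbb P^N$ with uniformly bounded $C^\gamma$ norm.

**Lemma 5.3.** *$\mathcal K$ is compact.*

*Proof.* Let $x_j\in\mathcal K$ converge in the Hilbert scheme to a subscheme $Y$. Its support is the Hausdorff limit of the $X_{x_j}$, and is connected of pure dimension $n$. We may assume that $u_{x_j}\to u$ uniformly.

*$Y$ is reduced.* For large $k$, the degree $k$ parts of the ideals of the $X_{x_j}$ converge to that of $Y$. If a form $f$ of degree $k$ vanishes on $Y_{\rm red}$, then its norm on $X_{x_j}$ tends to $0$. By Lemma 5.1(ii), its distance to the ideal of $X_{x_j}$ tends to $0$. So $f$ lies in the ideal of $Y$.

Consequently $X_{x_j}\to Y$ smoothly along $Y^{\rm reg}$. There, by Bedford–Taylor continuity, the powers of $\theta+dd^cu_{x_j}$ converge to those of $\omega=\theta+dd^cu$. The measure $\mu=V^{-1}\omega^n$ has mass $1$ on $Y^{\rm reg}$. It charges every component of $Y$, and no nowhere dense analytic subset.

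*$Y$ is normal.* Let $f$ be a section of $\mathcal O(k)$ on the normalization, with $k\geq1$. Since $u$ is bounded, the usual logarithmic cutoffs give $\chi_\epsilon\in C_c^\infty(Y^{\rm reg})$ with $0\le\chi_\epsilon\le1$, $\chi_\epsilon\to1$, and $\int d\chi_\epsilon\wedge d^c\chi_\epsilon\wedge\omega^{n-1}\le\epsilon$.

Transport $\chi_\epsilon f$ to $X_{x_j}$. For large $j$, its $\bar\partial$ has squared KE $L^2$ norm at most $C\epsilon$. Hörmander's estimate on $X_{x_j}^{\rm reg}$, together with normality of $X_{x_j}$, gives an element of $R_k$ within $C\sqrt\epsilon$ of it in $L^2$. By Lemma 5.1(ii), these elements are polynomials with bounded coefficients.

Let $j\to\infty$ and then $\epsilon\to0$. We obtain a polynomial equal to $f$ $\mu$-almost everywhere, hence everywhere. As $k$ is arbitrary, $Y$ is normal.

*$Y$ is KE.* Write $\mu_{x_j}=e^{-u_{x_j}}|\Omega_j|^{2/m}$, where $\Omega_j$ trivializes $mK\otimes\mathcal O(1)$ and $\mathcal O(1)$ has the Fubini–Study norm. The $\Omega_j$ are bounded in $L^{2/m}$. So they subconverge along $Y^{\rm reg}$ to a holomorphic $\Omega$ with $\mu=e^{-u}|\Omega|^{2/m}$. By Hurwitz's theorem, $\Omega$ has no zeros.

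Thus $-mK_Y\cong\mathcal O(1)$. Finiteness of $\int|\Omega|^{2/m}$ shows that $Y$ is klt, and $u$ defines a KE weight. The coordinates remain orthonormal in the limit. They form a basis of $H^0(-mK_Y)$ by Kawamata–Viehweg vanishing and constancy of the Hilbert polynomial. By (F1), $[Y]\in\mathcal K$. ∎

## 6. Moving a KE weight to a nearby variety

The next lemma extends a KE potential, up to a polynomially small error, to a neighbourhood of the whole variety, including its singular set.

**Lemma 6.1.** *For $x\in\mathcal K$ and small $\eta>0$, there is $U\in C^\infty(\mathbb P^N)$ that is $\theta$-psh on the $\eta$-neighbourhood of $X_x$ and satisfies*
$$|U-u_x|\le C\eta^c,\qquad\|U\|_{C^3}\le C\eta^{-3}.$$
*The constants are independent of $x$.*

*Proof.* Work in one of finitely many charts covering $\mathcal K$, and write $w_i=w_i(x,b)$. The function $\ell=\log\|\cdot\|_x$ is psh on $\hat X_x\setminus0$ and uniformly $C^\gamma$ on $\{|b|=1\}$.

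Let $r$ be small and $\epsilon=C_1r^\gamma$, with $C_1$ large. On the open cone $\mathcal N=\{\min_i|w-w_i|<r|b|/4\}$, define
$$\Psi(b,w)=\max_{i:\ |w-w_i|\le r|b|}\Big[\ell(b,w_i)+\epsilon\sum_{j\ne i}\log\max\big(|w-w_j|,\tfrac14r|b|\big)\Big].$$
Up to a term independent of $i$, the bracket equals
$$\ell(b,w_i)-\epsilon\log\max(|w-w_i|,\tfrac14r|b|).$$
The values $\ell(b,w_i)$ for admissible $i$ differ by at most $Cr^\gamma<\epsilon\log2$. Comparing with the nearest sheet, we see that an index with $|w-w_i|\ge r|b|/2$ never attains the maximum.

Thus, locally off $\{\Delta_x=0\}$, $\Psi$ is the maximum of a fixed finite set of psh functions. Being locally bounded, it extends across $\{\Delta_x=0\}$ as a psh function on $\mathcal N$. It is logarithmically homogeneous of degree $1+(d-1)\epsilon$. So
$$U_0=\frac2m\Big(\frac{\Psi}{1+(d-1)\epsilon}-\log|v|\Big)$$
is $\theta$-psh on the image of $\mathcal N$ in $\mathbb P^N$, and $|U_0-u_x|\le Cr^\gamma|\log r|$ there.

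By Lemma 4.1(a), this image contains the $3\eta$-neighbourhood of $X_x$ when $r=C\eta^{1/d}$. Extend $U_0$ by $u_x$ elsewhere, and average over $U(N+1)$ with a smooth kernel at scale $\eta$. ∎

Fix a compact semialgebraic set $M_1\subset M_0$. The interiors of finitely many such sets cover $M$.

**Proposition 6.2.** *Let $x\in\mathcal K$ lie over $P\in M_1$, and let $z\in Z$ satisfy $|z-x|\le\delta$, with $\delta$ small. Then $X_z$ has a weight $\psi$ with Bergman function at most $C$ such that*
$$|D(\psi)-h(P)|\le C\delta^c,\qquad W(\psi,\varphi_x)\le C\delta^c.$$

*Proof.* Take $U$ from Lemma 6.1 with $\eta=\delta^a$. For $a<1/d$, the variety $X_z$ lies in the $\eta$-neighbourhood of $X_x$, so $\psi=\phi_z+U$ is a weight.

Consider the following quantities attached to $(z,U)$:

* the energy $E(\psi)$ and the mass $\int e^{-U}d\beta_z$;
* the Gram matrix $\int v_i\bar v_j|v|^{-2}e^{-mU}d\mu_\psi$;
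* the $\mu_\psi$-integral of the $\vartheta$-average of $f(e^{i\vartheta}e^{-mU/2}v/|v|)$, for $f$ $1$-Lipschitz with $f(0)=0$.

Replacing $z$ by $x$ changes each of them by at most $C\eta^{-A}\delta^c$, by Lemmas 4.1(e) and 4.2. Then replacing $U$ by $u_x$ changes each by at most $C\eta^c$. Choose $a$ so small that both errors are positive powers of $\delta$.

For $(x,u_x)$ the Gram matrix is the identity. So an orthonormal basis for $\psi$ differs from the coordinates by a matrix $I+O(\delta^c)$. All the assertions follow. ∎

## 7. Hölder continuity on the moduli space

We need a lower bound for $D$ on strictly semistable varieties. The argument is modelled on [Li2, Be].

**Lemma 7.1.** *If $\pi(z)=P\in M_0$, then $D\ge h(P)$ on $X_z$.*

*Proof.* By [CGZ], every $\theta$-psh function on a subvariety of $\mathbb P^N$ is a decreasing limit of restrictions of smooth $\theta$-psh functions on $\mathbb P^N$. So it suffices to treat a continuous weight $\varphi$.

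By the Hilbert–Mumford criterion, some one-parameter subgroup has an orbit $z_\tau$, with $z_1=z$, that converges as $\tau\to0$ to a point $z_0$ of the closed orbit. This gives a test configuration. The associated geodesic ray from $\varphi$ extends to a bounded $S^1$-invariant psh weight $\Phi$ on the relative anticanonical bundle over the unit disc [Be, §2]. In a chart at $z_0$, write $\Phi_\tau=\phi_{z_\tau}+u_\tau$.

The function $D(\Phi_\tau)$ is bounded and convex in $-\log|\tau|$, hence nonincreasing in that variable. So
$$D(\varphi)\ge\lim_{\tau\to0}D(\Phi_\tau).$$
Since $D(\Phi_0)\ge h(P)$ by (F1), it remains to show that this limit is at least $D(\Phi_0)$.

Let $U$ be smooth and $\theta$-psh on $\mathbb P^N$, with $U>u_0$ on $X_{z_0}$. By upper semicontinuity, $U>u_\tau$ on $X_{z_\tau}$ for small $\tau$. Monotonicity and Lemma 4.2 give $\limsup E(\Phi_\tau)\le E(\phi_{z_0}+U)$. Letting $U$ decrease to $u_0$ gives $\limsup E(\Phi_\tau)\le E(\Phi_0)$.

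The maps $F_\tau$ of Lemma 4.1(c) are holomorphic in $\tau$, so $u_\tau(F_\tau p)$ is a bounded subharmonic function of $\tau$. Hence the average of $|u_\tau(F_\tau p)-u_0(p)|$ over $|\tau|=s$ tends to $0$ with $s$. By dominated convergence and Lemma 4.1(c),(d), we get $\int e^{-\Phi_\tau}\to\int e^{-\Phi_0}$ along some sequence $\tau\to0$. This proves the lemma. ∎

For $P,Q\in M_1$, take $x,y\in\mathcal K$ over them and put
$$\Theta(P,Q)=W(\varphi_x,\varphi_y)+|h(P)-h(Q)|.$$
This is a bounded pseudodistance on $M_1$.

**Lemma 7.2.** *If $\operatorname{dist}(x,\pi^{-1}(Q))<\delta$ and $\operatorname{dist}(y,\pi^{-1}(P))<\delta$, then $\Theta(P,Q)\le C\delta^c$.*

*Proof.* We may assume that $\delta$ is small. Take $z\in\pi^{-1}(Q)$ within $\delta$ of $x$, and let $\psi$ be the weight on $X_z$ from Proposition 6.2. By Lemma 7.1,
$$h(Q)\le D(\psi)\le h(P)+C\delta^c.$$
By symmetry, $|h(P)-h(Q)|\le C\delta^c$.

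The closure of the orbit of $z$ contains $y$. Apply Proposition 6.2 to $y$ and a point of this orbit within $\delta$ of $y$. This gives a second weight $\psi'$ on $X_z$, with $D(\psi')\le h(Q)+C\delta^c$ and $W(\psi',\varphi_y)\le C\delta^c$.

By Lemma 7.1, both $\psi$ and $\psi'$ minimize $D$ up to $C\delta^c$. Their Bergman functions are uniformly bounded. Theorem B gives $W(\psi,\psi')\le C\delta^c$, and the triangle inequality concludes the proof. ∎

The set $\mathcal K$ is not known to be semialgebraic. We therefore first prove an estimate whose constant depends on one of the two points, and then remove that dependence.

**Proposition 7.3.** *$\Theta\le C\rho^c$ on $M_1\times M_1$.*

*Proof.* Normalize $\rho\le1$. Choose a compact semialgebraic set $\mathcal C$ with $\mathcal K\subset\mathcal C\subset Z$. For $P\in M_1$ and $0<\delta\le1$, let $e(P,\delta)$ be the supremum of
$$\operatorname{dist}(x,\pi^{-1}(Q))+\operatorname{dist}(y,\pi^{-1}(P)).$$
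The supremum is over $Q\in M_1$ with $\rho(P,Q)\le\delta$, over $y\in\mathcal C\cap\pi^{-1}(Q)$, and over $x\in\mathcal C$ in the closed orbit above $P$. The function $e$ is bounded, and it is semialgebraic by Tarski–Seidenberg.

For fixed $P$, we claim that $e(P,\delta)\to0$ as $\delta\to0$. For the second summand this follows from compactness of $\mathcal C$. For the first, let $Q_j\to P$. By Lemma 5.3, points of $\mathcal K$ over $Q_j$ subconverge to a point of the closed orbit above $P$. Translating by a fixed group element shows that $\operatorname{dist}(x,\pi^{-1}(Q_j))\to0$ for each $x$ in that orbit. These functions of $x$ are $1$-Lipschitz, so the convergence is uniform on the compact intersection of the orbit with $\mathcal C$.

The graphs of the functions $e(P,\cdot)$ lie in plane algebraic curves of bounded degree. Their leading Puiseux exponents at $0$ are therefore bounded below by a rational $c_0>0$ independent of $P$. Thus
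$$\Gamma(P)=1+\sup_\delta\delta^{-c_0}e(P,\delta)$$
is a finite semialgebraic function. Lemma 7.2 gives, for some $c_1>0$,
$$\Theta(P,Q)\le C\,\Gamma(P)\,\rho(P,Q)^{c_1}\qquad(P,Q\in M_1). \tag{7.1}$$

Choose closed semialgebraic sets $M_1=T_0\supset T_1\supset\dots\supset T_k=\emptyset$ such that $\Gamma$ is continuous on each $T_i\setminus T_{i+1}$. By (F5), $\Gamma\le C\operatorname{dist}(\cdot,T_{i+1})^{-A}$ there, where the distance to $\emptyset$ is taken to be $1$.

We prove by descending induction on $i$ that $\Theta(P,Q)\le C\rho(P,Q)^c$ for all $P\in T_i$ and $Q\in M_1$. Put $\delta=\rho(P,Q)>0$. If $\operatorname{dist}(P,T_{i+1})\ge\delta^{c_1/(2A)}$, then (7.1) gives the bound $C\delta^{c_1/2}$. Otherwise choose $P'\in T_{i+1}$ within $\delta^{c_1/(2A)}$ of $P$. Then
$$\Theta(P,Q)\le\Theta(P',P)+\Theta(P',Q),$$
and the induction hypothesis applies to both terms. ∎

## 8. Proof of Theorem A

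Part (3) is contained in Proposition 7.3. For the upper bounds in (1) and (2), we may assume that $\delta=\rho(P,Q)$ is small. Then $P$ and $Q$ lie in a common set $M_1$. By Proposition 7.3, we can choose $x,y\in\mathcal K$ over $P,Q$ with $W_1(\nu_x,\nu_y)\le C\delta^c$.

### The embedded varieties

The support of $\nu_x$ is $S_x=\{\|v\|_x=1\}$. By Lemmas 4.1(b) and 5.2, $\nu_x(B(v,r))\ge cr^A$ for $v\in S_x$, and likewise for $y$. Testing against $(r-|\cdot-v|)_+$ gives $d_H(S_x,S_y)\le C\delta^c$. Since $|v|^2=e^{-mu_x}$ on $S_x$, we obtain
$$d_H(X_x,X_y)\le C\delta^c,\qquad|u_x(p)-u_y(q)|\le C(\delta+\operatorname{dist}(p,q))^c \tag{8.1}$$
for $p\in X_x$ and $q\in X_y$.

On $\mathcal C\times\mathcal C$, the function $d_H(X_z,X_{z'})$ is continuous and semialgebraic, and it vanishes only on the diagonal. By (F5),
$$\rho(\pi z,\pi z')\le C|z-z'|\le C\,d_H(X_z,X_{z'})^c. \tag{8.2}$$
Inequalities (8.1) and (8.2) prove part (2). They also show that $|x-y|\le C\delta^c$.

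### The metric tensors

Work in a chart containing $x$ and $y$. Put $\sigma=\sigma_x$, and let $F$ be the map of Lemma 4.1(c) over $\{\sigma>r\}$. By (8.1) and (8.2), there is $\eta=C\delta^c$, independent of $r$, that bounds both $|x-y|^{1/d}$ and $|u_x-u_y\circ F|$. Take $r=\eta^a$ with $a>0$ small.

Let $\omega=dd^c\varphi_x$ and $\omega'=F^*dd^c\varphi_y$, and let $\lambda_i$ be the eigenvalues of $\omega'$ relative to $\omega$. By the KE equations and Lemma 4.1(c),(d),
$$\prod\lambda_i=F^*\mu_y/\mu_x=1+O(\eta^c). \tag{8.3}$$
The form $\theta'=\frac1mdd^c\log|b|^2$ is preserved by $F$. Near the two varieties, it differs from $\theta$ by $dd^c$ of a fixed smooth function. So $\omega'-\omega=dd^cf$ with $|f|\le C\eta$.

Choose a cutoff $\chi$ on $\mathbb P^n$, supported in $\{\sigma>r\}$ and equal to $1$ on $\{\sigma\ge2r\}$, with $0\le\chi\le1$ and $\pm dd^c\chi\le Cr^{-4}\theta'$. Integrating by parts,
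$$\Big|\int\chi\sum(\lambda_i-1)\,d\mu_x\Big|=\frac nV\Big|\int f\,dd^c\chi\wedge\omega^{n-1}\Big|\le C\eta r^{-4}.$$
Combine this with (8.3) and the inequality $(\sqrt\lambda-1)^2\le\lambda-1-\log\lambda$. We find that
$$g_1=\mathbf 1_{\{\sigma\ge2r\}}\max_i|\sqrt{\lambda_i}-1|\quad\text{satisfies}\quad\int g_1\,d\mu_x\le C\eta^c.$$

Next, let $g_2=\mathbf 1_{\{2r\le\sigma\le4r\}}|\nabla\log\sigma|$, with the gradient taken in the KE metric. The smooth form $dd^c\log(1+\sigma^2/r^2)+C\theta'$ is nonnegative. On $\{2r\le\sigma\le4r\}$ it dominates $c\,i\partial\log\sigma\wedge\bar\partial\log\sigma$. Its integral against $\omega^{n-1}$ is $CV$. Therefore $\int g_2^2\,d\mu_x\le C$. Cauchy–Schwarz and Lemma 4.1(d) give
$$\int g_2\,d\mu_x\le Cr^c.$$

### The distances

Write $d_x,d_y$ for the KE distances. Apply (2.2) to $g_1+g_2$, and let $\kappa$ be a sufficiently small positive power of $\eta$. Outside a set of pairs $(p,q)$ of measure at most $C\kappa$, both points lie in $\{\sigma>4r\}$ and
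$$\int_{\gamma_{pq}}(g_1+g_2)\le\kappa<\log2.$$
Such a geodesic cannot reach $\{\sigma=2r\}$, because crossing from $\sigma=4r$ would contribute at least $\log2$ to $\int g_2$. So $F\circ\gamma_{pq}$ is defined, and
$$d_y(Fp,Fq)\le d_x(p,q)+\kappa.$$
The same argument applies to $F^{-1}$ on $X_y$, with the same function $\sigma$ on $\mathbb P^n$. By (8.3), we conclude that
$$|d_y(Fp,Fq)-d_x(p,q)|\le\kappa \tag{8.4}$$
outside a set of pairs of measure at most $C\kappa$.

Let $G\subset X_x$ be the set of $p$ for which (8.4) holds outside a set of $q$ of measure at most $\sqrt\kappa$. The complements of $G$ and $F(G)$ have measure at most $C\sqrt\kappa$. Put $s=C'\kappa^{1/(4n)}$ with $C'$ large. By the volume bound in (F4), both $G$ and $F(G)$ are $s$-dense.

Given $p,p'\in G$, the same volume bound provides $q\in B(p',s)$ such that (8.4) holds for both $(p,q)$ and $(p',q)$. Hence
$$|d_y(Fp,Fp')-d_x(p,p')|\le2s+2\kappa.$$
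Thus $d_{GH}(X_P,X_Q)\le Cs\le C\delta^c$. This proves part (1). ∎

### Proof of the Corollary

By (F3), the fibres near $t=0$ are K-semistable. If $\operatorname{Aut}(X_0)$ is finite, then $X_0$ is K-stable, and so are the nearby fibres. A local frame of the direct image of the relative $-mK$ gives a holomorphic map from a smaller disc to $Z$. Its composition with $\pi$ is the map $t\mapsto[X_t']$, which is therefore locally Lipschitz. Apply Theorem A(1). ∎

### The exponent is at most 1/4 for cubic surfaces

Let $X_t$ be a generic smoothing of the Cayley cubic $X_0$. By the construction in [Sp], the spaces $X_t$, with distances multiplied by $|t|^{-1/4}$ and based on a vanishing cycle, converge to the Eguchi–Hanson space.

Suppose that $d_{GH}(X_t,X_0)=o(|t|^{1/4})$ along a sequence. Then the Eguchi–Hanson space would be a pointed blow-up limit of the fixed orbifold $X_0$. This is impossible, since all such limits are flat orbifolds. So $d_{GH}(X_t,X_0)\ge c|t|^{1/4}$, while $\rho([X_t],[X_0])\le C|t|$. Hence $\alpha\le1/4$.
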